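\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{setup}[theorem]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
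\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Supp}{\operatorname{Supp}}

\begin{document}

\title[Primitive automorphisms of threefolds]
{Primitive automorphisms of positive entropy on projective threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an automorphism of positive entropy of a complex projective
threefold either has an iterate preserving a rational fibration, or is
birationally a finite quotient of an automorphism of an abelian threefold.
Nothing is assumed about the canonical class or the dynamical degrees.
We deduce the structure of threefolds of dynamical rank two, and a
restriction on the dynamical degrees that occur in dimension three.
\end{abstract}

\subjclass[2020]{14J50, 32H50, 14J30, 14G40}
\keywords{primitive automorphism, topological entropy, Kummer example, Green current}

\maketitle

\section{Introduction}

Let $f$ be an automorphism of a complex projective variety $X$, with
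dynamical degrees $d_i(f)$. It has {\it positive entropy} if $d_1(f)>1$.
It is {\it primitive} if no iterate of $f$ permutes the fibres of a dominant
rational map $X\dashrightarrow Y$ with $0<\dim Y<\dim X$.
It is a {\it Kummer example} if it is birationally conjugate to the map induced
on $A/\Gamma$ by an automorphism of an abelian variety $A$ normalizing a finite
group $\Gamma\le\Aut(A)$. Automorphisms of $A$ need not fix the origin.

Our main result is the following.

\begin{theorem}\label{ThA}
Every primitive automorphism of positive entropy of a complex projective
threefold is a Kummer example.
\end{theorem}

Zhang \cite[Theorem 1.1]{Z1} reached an abelian threefold from two hypotheses:
$X$ is minimal, and it carries two independent commuting automorphisms of
positive entropy. In \cite{Z2} he weakened the first to the condition that $X$
is not rationally connected. Theorem \ref{ThA} concerns a single automorphism
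of an arbitrary threefold.

The problem of finding the primitive automorphisms goes back to \cite{Z0} and
is discussed in Oguiso's survey \cite{Og}. Oguiso and Truong \cite{OT}
constructed such maps on a rational threefold and on a Calabi--Yau threefold,
both of them Kummer examples. In the other direction, Lesieutre \cite{Le}
proved that a primitive automorphism of positive entropy of a smooth threefold
with $K_X\not\equiv0$ has an iterate which descends along a divisorial
contraction. His method does not go past flips, and does not apply when
$K_X\equiv0$. Cohomological restrictions were found by Lo Bianco \cite{LB}.

\begin{corollary}\label{CorB}
Let $G\cong\Z^{\oplus2}$ act on a projective threefold $X$, with every
non-trivial element of positive entropy. Then $X$ is birational to a finite
quotient $A/\Gamma$ of an abelian threefold, in such a way that every element
of $G$ lifts to $A$.
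\end{corollary}

\begin{corollary}\label{CorC}
Let $f$ be an automorphism of positive entropy of a projective threefold.
Then either $d_1(f)=d_2(f)$ is a Salem number or a quadratic unit, or
$d_1(f)=|\alpha|^2$ for an algebraic unit $\alpha$ of degree at most six.
\end{corollary}

\begin{remark}\label{rThA}
\begin{itemize}
\item[(1)]
The main difficulty is the case $d_1(f)=d_2(f)$. The sum $\theta$ of the nef
eigenclasses of $f$ and $f^{-1}$ is then not big, and $K_X$ could be positive
in the direction on which $\theta$ vanishes. The key step is Claim \ref{rigid}:
on a suitable conjugate of $X$, the class $\theta$ contains only one closed
positive current. Its proof is arithmetic. It forces the Lyapunov decomposition
of a semistable equivariant bundle to be algebraic (Claim \ref{oneexp}).
The resulting foliations are excluded by birational geometry.
\item[(2)]
Several ideas are borrowed. Differentiating small sections comes from
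Diophantine approximation, and varying the metric at one place from the
equidistribution method of Szpiro--Ullmo--Zhang and Yuan. The limit metrics are
built as in \cite{YZ2}. Claim \ref{trans} adapts Dujardin's analysis of laminar
currents \cite{Du,Du2}. The restriction arguments in Claim \ref{exist} are in
the spirit of \cite{Ku}, and the end of Claim \ref{three} follows Briend and
Duval \cite{BD}. The passage from holomorphic Lyapunov directions to a torus
also underlies the work of Cantat and Dupont \cite{CD} on surfaces.
\end{itemize}
\end{remark}

Theorem \ref{ThA} has no analogue for surfaces, as Wehler $K3$ surfaces show.
We do not know the answer to the following.

\begin{question}
Does Theorem \ref{ThA} hold in every odd dimension?
\end{question}

Primitive automorphisms with $d_1=d_2$ do exist.

\begin{example}
Let $A=(\C/\Z[i])^3$, and let $f$ be given by the companion matrix of
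$t^3-2it^2-2it-1$. This polynomial is irreducible over $\Q(i)$, and its roots
have moduli $s,1,s^{-1}$ with $s>1$. So $d_1(f)=d_2(f)=s^2$. No iterate of $f$
preserves a non-zero proper abelian subvariety, and $f$ is primitive.
It descends to the rationally connected threefold $A/\langle i\rangle$.
\end{example}

\section{Proof of the Theorem and Corollaries}

\begin{setup}\label{conv}
Until the end of \ref{end} we assume that $f$ is primitive, has positive entropy
and is not a Kummer example, and we look for a contradiction. By equivariant
resolution, $X$ is smooth. We freely replace $f$ by an iterate and $X$ by a
smooth equivariant blowup. {\it Invariant} means invariant under some iterate.
Let $H$ be very ample, with Fubini--Study form $\omega$. We normalize
$dd^c\log|z|=\delta_0$, and write psh for plurisubharmonic.

Put $\lambda_\pm=d_1(f^{\pm1})$, so that $\lambda_-=d_2(f)$. Take non-zero nef
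classes with $f^*\theta_\pm=\lambda_\pm^{\pm1}\theta_\pm$, and set
$$\theta=\theta_++\theta_-,\qquad \zeta=\theta_+\theta_-.$$
By \cite[Lemma 4.4]{DS} we have $\zeta\ne0$, and either
$\theta_+^2=\theta_-^2=0$, or else $\theta^3>0$ and $\lambda_+\ne\lambda_-$.
Comparing eigenvalues shows that every invariant curve class is
{\it $\theta$-trivial}, that is, orthogonal to $\theta_\pm$. For a divisor
class $M$,
\begin{equation}\label{hodge}
f^*M=M,\quad M\zeta=0\quad\Longrightarrow\quad M\theta_\pm\equiv0 .
\end{equation}
Indeed $M^2\theta_\pm=0$, so the Hodge index theorem gives
$M\theta_\pm\equiv c\zeta$, and $c=0$ by comparing eigenvalues.

Slopes $\mu$ are taken with respect to the movable class $\zeta$ unless
another class is named; see \cite{GKP}. The Harder--Narasimhan filtration of an
equivariant sheaf is invariant. A semistable equivariant sheaf is
{\it minimal} if it has no invariant subsheaf of the same slope and of smaller
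positive rank.
\end{setup}

\begin{claim}\label{basic}
\begin{itemize}
\item[(1)]
There are only finitely many invariant prime divisors, and they include all
prime divisors $D$ with $D\zeta=0$. The $\theta$-trivial curves do not
cover $X$.
\item[(2)]
If $V\subseteq X$ is a non-empty invariant Zariski open set, every linear
representation of $\pi_1(V)$ has finite image. In particular, finite \'etale
covers of $V$ have $b_1=0$.
\item[(3)]
An invariant foliation of rank one or two has pseudo-effective canonical class
on every smooth model of $X$. Also $\mu_{\max}(T_X)\le0$.
\end{itemize}
\end{claim}

\begin{proof}
Suppose that $q(X)>0$. By primitivity the Albanese map is generically finite and
$\kappa(X)=0$. It is then birational \cite{Ka}, and $f$ is a Kummer example.
So $q(X)=0$.

(1) Infinitely many invariant divisors would satisfy a linear equivalence
relation. This gives a non-constant rational function which an iterate of $f$
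multiplies by a constant. Next, the rational functions whose polar divisor is
orthogonal to $\zeta$ form an invariant field. Its transcendence degree is less
than three, since $\zeta$ is positive on big divisors. So the field is $\C$, and
only finitely many prime divisors are orthogonal to $\zeta$. A covering family
of $\theta$-trivial curves would sweep out infinitely many.

(2) Let $X'\to X$ be a generically finite Galois cover to which $f$ lifts. An
iterate of the lift commutes with the Galois group $\Gamma$. An invariant
fibration of $X'$ can be made an equivariant morphism, by closing up the family
of fibres in the Hilbert scheme. If the fibres are curves, their class is
invariant. If they are surfaces $F$ which $\Gamma$ does not permute, then some
$F\cdot\gamma F$ is the invariant class of a covering family of curves.
Both contradict (1). So the lift is primitive, and $q(X')=0$ as above.

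We may assume that $f(V)=V$ and that $X\setminus V$ is a simple normal crossing
divisor. The core fibration of this pair \cite{Ca} is canonical, and a pair of
general type has finite automorphism group. So $V$ is special. By \cite{CDY},
linear representations of the fundamental group of a special smooth
quasi-projective variety have virtually nilpotent image. An infinite image thus
gives a characteristic finite cover $V'\to V$ with $b_1(V')>0$. The map $f$ lifts
to $V'$, whose compactification therefore has $q=0$. So $V'$ has a non-constant
unit. An iterate of $f$ multiplies it by a constant, which is impossible.

(3) By \cite{CP}, a foliation with positive minimal slope for some movable class
has algebraic leaves. If the canonical class of a foliation is not
pseudo-effective, we apply this to a maximal destabilizing subsheaf, using
\cite{BDPP}. The algebraic part of the foliation is then a non-trivial invariant
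fibration. For the same reason, $\mu_{\max}(T_X)>0$ forces $T_X$ to be semistable
with $K_X\zeta<0$. In that case apply \cite{MM} to $H+t\theta$ and to complete
intersection curves whose class is close to the ray of $\zeta$. It covers $X$ by
rational curves whose $(H+t\theta)$-degree is bounded independently of $t$.
Their classes lie in a finite set, so they are $\theta$-trivial for large $t$.
This contradicts (1).
\end{proof}

\begin{setup}\label{U}
Let $Z$ be the sum of the prime divisors orthogonal to $\zeta$, and put
$U=X\setminus Z$. By \eqref{hodge}, $\theta$ is numerically trivial on $Z$.
Exceptional divisors of equivariant blowups lie in $Z$. So such blowups do not
change slopes, and we may use them to make any equivariant torsion-free sheaf
locally free.

Let $W\in|H|$ be very general. Then $\theta|_W$ is nef and big. A
$\theta$-trivial curve in $W$ deforms with $W$, so it lies in $Z$ by Claim
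\ref{basic}(1). Thus $Z\cap W$ is the negative definite null locus of
$\theta|_W$. Restricting to such surfaces gives the following.
\begin{itemize}
\item[(a)]
$\theta-J$ is ample on $W$ for some effective $J$ supported on $Z$.
\item[(b)]
On a finite \'etale cover of $U$, holomorphic functions are constant and
meromorphic functions are rational. This follows from Grauert's contraction
theorem and the Hartogs--Levi extension theorems. So saturated analytic
subsheaves of algebraic bundles on $U$ are algebraic.
\item[(c)]
If $M\theta\equiv0$, a closed positive current in the class $M$ is a divisor
supported on $Z$.
\item[(d)]
If $J$ is effective and supported on $Z$, a closed positive current in the class
$t\theta+J$ dominates $[J]$.
\end{itemize}
\end{setup}

\begin{claim}\label{ss}
A semistable equivariant sheaf $E$ is semistable with respect to $\theta_\pm B$
for every ample class $B$.
\end{claim}

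\begin{proof}
Put $Q(x,y)=\theta_+xy$ and $\Delta=2rc_2-(r-1)c_1^2$, where $r$ is the rank.
We have $\Delta(E)\theta_+=0$. Let $E_i$, of rank $r_i$, be the
Harder--Narasimhan factors for $\theta_+B$. Bogomolov's inequality
$\Delta(E_i)\theta_+\ge0$ follows from \cite[\S3]{La} by approximating $\theta_+$
with ample classes. So the classes $\xi_i=c_1(E_i)/r_i-c_1(E)/r$ satisfy
$\sum r_iQ(\xi_i,\xi_i)\ge0$.

Let $a_i=Q(\xi_i,B)$ and $b_i=Q(\xi_i,\theta_-)$. The $a_i$ decrease. The partial
sums of the $r_ib_i$ are non-positive, and the total sum is zero. Hence
$\sum r_ia_ib_i\le0$. We may assume that $Q$ is non-degenerate on the plane
spanned by $B$ and $\theta_-$. By the Hodge index theorem, for some $c>0$,
$$c\,Q(\xi_i,\xi_i)\le 2Q(B,\theta_-)a_ib_i-Q(B,B)b_i^2-Q(\theta_-,\theta_-)a_i^2 .$$
Summing, we find that $b_i=0$, and that $\xi_i$ is proportional to $\theta_-$
modulo $\ker Q$.

Let $\iota(B)$ be $\mu_{\max}(E)-\mu(E)$ for the class $\theta_+B$, divided by
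$B\zeta$. The subsheaf $E_1$ now shows that $\iota(B')\ge\iota(B)$ for every
ample $B'$. So $\iota$ is constant. As $\iota(f^*B)=\lambda_-^{-1}\iota(B)$, it
is zero. The case of $\theta_-$ is symmetric.
\end{proof}

\begin{definition}\label{adm}
If $\lambda_+\ne\lambda_-$, put $T=0$. Suppose that $\lambda_+=\lambda_-=\lambda$.
Then $\lambda$ is a simple eigenvalue of $(f^{\pm1})^*$ on $H^{1,1}$, and all the
others have smaller modulus \cite{Tr}. The Green currents
$T_\pm=\lim\lambda^{-n}(f^{\pm n})^*\omega$ have H\"older potentials, and the
potentials converge uniformly \cite{DS2}. We normalize $\theta_\pm=[T_\pm]$ and
put $T=T_++T_-$. Note that $T_\pm\wedge T_\pm=0$.

Let $E$ be a vector bundle of rank $r$ with a smooth metric $h_0$. A singular
semi-definite Hermitian form $h$ on $E|_U$ is {\it admissible} if it grows at
most polynomially along $Z$ and there is $C$ such that, for every local
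holomorphic section $v$, the function $\log|v|_h$ is $-\infty$ or is quasi-psh
with
$$dd^c\log|v|_h\ge-CT-c_1(E,h_0)/r .$$
Sums of admissible forms are admissible. The generic kernel of a form with
$\log|v|_h$ quasi-psh is an analytic subsheaf. Indeed, on almost every fibre of
the projectivized bundle it is cut out by the multiplier ideal of a large
multiple of $\log|v|_h$.
\end{definition}

\begin{claim}\label{exist}
\begin{itemize}
\item[(1)]
A minimal semistable equivariant bundle $E$ has an admissible form with
$\det h\not\equiv0$.
\item[(2)]
If $M$ is an invariant real class with $M\zeta=0$, then $M+J+C[T]$ is
pseudo-effective for some $C$ and some effective $J$ supported on $Z$.
\end{itemize}
\end{claim}

\begin{proof}
In (1) put $D=c_1(E)/r$. In (2) put $E=\OO_X$ and $D=M$.

Fix a rational $\ep>0$ and a positive combination $\vartheta$ of $\theta_\pm$.
Choose a rational class $A$ with $A-\vartheta$ ample and small, and replace $D$
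by a close rational class. Let $Y\in|NA|$ be general, with $N$ large. For large
divisible $m$ let $\cE=S^mE^*(mD)$, of rank $\rho$. We write $o(1)$ for terms
whose upper limit as $m\to\infty$ tends to zero as the approximations improve.
For $0\le s\le1$, $B=\ep H+sA$, and any subsheaf $\cF\subseteq\cE|_Y$, we assert:
\begin{align}
h^0(Y,\cF(mB))&\le\tfrac12Nm^2\big(\rk\cF\cdot B^2A+\rho\,o(1)\big),\label{e0}\\
h^1(Y,\cE(mB))&\le Nm^2\rho\,o(1),\label{e1}\\
h^1(Y,\cE(m\ep H-msA))&\le Nm^2\rho\big(\ep H\vartheta^2+o(1)\big).\label{e2}
\end{align}

By Claim \ref{ss}, \eqref{hodge}, and the subadditivity of $\mu_{\max}$ in the
curve class, the maximal slopes of $\cE$ and $\cE^*$ for $AB$ and for $A^2$ are
$m\,o(1)$. By Mehta--Ramanathan this persists on general curves $C\subset Y$ in
large multiples of $B$ or $A$. On a curve, $h^0\le\rk\cdot\max(\mu_{\max}+1,0)$.
Filtering by the order of vanishing along $C$ gives \eqref{e0}; by monotonicity it
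suffices to treat a fine finite set of values of $s$. The same slope bound gives
$h^2(Y,\cE(mB))=0$. Invariant curve classes are orthogonal to $\vartheta$, so
Riemann--Roch reads $\chi(Y,\cE(mB))=\frac12Nm^2\rho(B^2A+o(1))$. This gives
\eqref{e1}. We get \eqref{e2} from the case $s=0$ of \eqref{e1} by repeated use of
$h^1(Y,\cF(-C))\le h^1(Y,\cF)+h^0(C,\cF)$.

By \ref{U}(a) there are a multiple $\vartheta'$ of $\theta$ and an effective $J$
on $Z$ such that $E$ twisted by $\vartheta'-D-J$ is ample on some very ample
surface. The same holds with $(f^n)^*\vartheta'$ in place of $\vartheta'$. Let
$A'$ approximate $\vartheta'$, and put $\cG=\cE(m\ep H)$ with $\ep$ small. Serre
duality and the restriction sequences of that surface give
$H^1(X,\cG(mJ-mA'))=0$. By \eqref{e2}, the cokernel of
$H^1(\cG(-mA'))\to H^1(\cG)$ has dimension at most
\begin{equation}\label{defect}
m^3\rho\big(\ep H\vartheta'^2+o(1)\big).
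\end{equation}
So \eqref{defect} bounds the rank of $H^1(\cG)\to H^1(\cG(mJ))$.

Now take $\vartheta=t\theta$. By \eqref{e1}, the sheaf $\cG(mA)$ has
$m^3\rho(v+o(1))$ independent sections on the thickened surface $(m/N)Y$, where
$$v=\tfrac12\int_0^1(\ep H+s\vartheta)^2\vartheta\,ds
\ge\tfrac16t^3\theta^3+\tfrac12\ep t^2H\theta^2 .$$
A subspace of codimension at most \eqref{defect} lifts to $H^0(X,\cG(mA+mJ))$.
By \eqref{e0}, the lifts generate a subsheaf of corank at most
$\rho(\ep H\vartheta'^2/v+o(1))$. For a fixed large $t$, this fraction of $\rho$
is as small as we like, for all small $\ep$. If $\lambda_+\ne\lambda_-$, every
$t>0$ will do: either $\theta^3>0$, or a suitable $f^n$ makes $H\vartheta'^2$
arbitrarily small. Letting $\ep\to0$, and also $t\to0$ if $\lambda_+\ne\lambda_-$,
proves (2).

In (1), our sections define a singular metric $e^{-2\varphi}$ on the twisted
hyperplane bundle of the space of lines in $E$. As the corank is small,
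$\varphi$ has small Lelong numbers at every point of a general fibre, and
$e^{-2(r+1)\varphi}$ is integrable there. The positivity of direct images of
relative adjoint bundles \cite{BP,HPS} gives a non-zero form $h$ on $E$. It
satisfies the inequality of Definition \ref{adm}, with $CT$ replaced by a smooth
form in $(r+1)(A+\ep H)$, up to a small error, and with poles bounded by $(r+1)J$.
Normalizing and passing to the limit gives a non-zero admissible form.

Take an admissible $h$ of maximal generic rank. Its kernel is contained in that of
every admissible form, so it is invariant. It is algebraic by \ref{U}(b).
Intersecting the curvature of the determinant of the quotient with $\zeta$ shows
that the quotient has slope at most $\mu(E)$. As $E$ is minimal, the kernel is zero.
\end{proof}

\begin{claim}\label{nofol}
No invariant foliation $\cF$ of rank $k\in\{1,2\}$ has $K_\cF\cdot\zeta=0$.
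\end{claim}

\begin{proof}
Otherwise $K_\cF$ is numerically equivalent to an effective divisor on $Z$, by
Claim \ref{basic}(3), \eqref{hodge} and \ref{U}(c). Assume that $Z$ has simple
normal crossings. Run a $(K_X+Z)$-minimal model program using only $\theta$-trivial
rays; it need not be equivariant. It terminates since $\dim X=3$, and it meets no
Mori fibre space by Claim \ref{basic}(1). We reach a $\Q$-factorial dlt pair
$(X',Z')$ with $K_{X'}+Z'$ non-negative on all $\theta$-trivial curves, hence nef
on $Z'$.

Let $\cF'=\cF\cap T_{X'}(-\log Z')$. Then $K_\cF\equiv N$ and $K_{\cF'}\equiv N'$,
with $0\le N\le N'$ supported on $Z'$. Suppose that $N'\ne0$. By negative
definiteness, $N'$ is negative on a general hyperplane section $C$ of some
component $E$ of $Z'$. Along $C$ the pair has quotient singularities, and there is
an exact sequence of orbifold bundles
$$0\to\OO_E\to T_{X'}(-\log Z')|_E\to T_E(-\log\operatorname{Diff})\to0 .$$
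So $\det\cF'|_C$ is a subsheaf of positive degree in an exterior power of the last
term. But $K_E+\operatorname{Diff}$ is nef, and tensor powers of the orbifold
cotangent bundle of such a pair are generically semipositive \cite{CP}. Hence
$N'=0$, and $K_\cF\equiv0$ on $X'$. The singularities of $\cF$ are canonical, by
Claim \ref{basic}(3) and the negativity lemma.

We assert that some quasi-\'etale cover $X''\to X'$ is an equivariant
compactification of a commutative algebraic group. If $k=1$, then $K_\cF$ is
torsion, and on the index-one cover $\cF$ is generated by a global vector field.
The Zariski closure of its flow has a dense orbit, by primitivity. If $k=2$ we use
\cite[Theorem 1.1]{DO}, which describes the codimension one foliations with
canonical singularities and $K_\cF\equiv0$ on klt varieties. After a quasi-\'etale
cover, such a foliation is a fibration over a curve, or is pulled back from a factor
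which compactifies a commutative group. As $\cF$ has no algebraic part, this factor
is the whole cover.

The cover $X''$ corresponds to a finite \'etale cover of $U$. So $q(X'')=0$ and the
group is affine. The divisor $-K_{X''}$ is a positive combination of the boundary
components. Not all of them lie over $Z$, by \ref{U}(b). Hence $K_X\zeta<0$,
contradicting Claim \ref{basic}(3).
\end{proof}

\begin{setup}\label{unequal}
{\bf Proof of Theorem \ref{ThA} when $d_1(f)\ne d_2(f)$.}
Here $T=0$, and every invariant divisor class is orthogonal to $\zeta$. So $T_X$ is
semistable of slope zero. Let $E\subseteq T_X$ be an invariant subsheaf of least
positive rank. By Claim \ref{exist}(2) and \ref{U}(c), $c_1(E)$ is supported on
$Z$. By Claim \ref{exist}(1) and \ref{U}(d), $E|_U$ therefore has a seminegative
singular metric with flat determinant. Such a metric is smooth and flat
\cite[\S26]{HPS}.

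By Claim \ref{basic}(2), $E$ is trivial on a characteristic finite cover of $U$,
which again satisfies our standing assumptions. Its sections there form a
finite-dimensional space, by \ref{U}(b). An eigenvector of $f$ spans an invariant
foliation of rank one. This contradicts Claim \ref{nofol}.

\medskip
From now on $\lambda_+=\lambda_-=\lambda$. Then $\theta^2=2\zeta$ and $\theta^3=0$.
By Siu's bigness criterion, $D+t\theta$ is big for large $t$ whenever $D\zeta>0$.
Consequently
\begin{equation}\label{ray}
\text{every $\theta$-trivial movable curve class is a multiple of $\zeta$.}
\end{equation}
\end{setup}

We regard currents of order zero as densities with respect to a common measure.
The notation $|\Xi|\le S$ means that $|\Xi(v,\bar v)|\le S(v,\bar v)$ for all $v$,
almost everywhere.

\begin{claim}\label{trans}
The kernels of $T_+$ and $T_-$ span the tangent space almost everywhere. Further,
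let $\Xi$ be a $(1,1)$-current of order zero on an open set, possibly
vector-valued. Suppose that for some $\beta\in\R$, all $\eta>0$ and all $n\in\Z$,
$$|\Xi|\le C_\eta\,\lambda^{\beta n+\eta|n|}(\lambda^nT_++\lambda^{-n}T_-).$$
Then $\Xi=0$ if $0<|\beta|<1$, and also if $\Xi\ge0$ and $\beta\ne\pm1$.
\end{claim}

\begin{proof}
If the first assertion fails, some non-zero positive current, not necessarily
closed, is dominated by both $T_+$ and $T_-$. By slicing, the same holds on some
very general $W$, where we now work.

The currents $T_\pm$ are limits of $\lambda^{-n}[C_n]$, where
$C_n=W\cap f^{\mp n}(H_1)$ for a generic $H_1\in|H|$. These curves are smooth, and
have genus $O(\lambda^n)$ by adjunction. Take a general pencil
$\varpi:W\dashrightarrow\PP^1$ and a grid of squares $Q$ of side $\ell$. By
Riemann--Hurwitz, all but $O(\lambda^n)$ of the sheets of $C_n$ over the squares,
counted together, are graphs of bounded area. As in \cite{Du}, they converge over
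each $Q$ to a uniformly laminar current $T_{\pm,Q}\le T_\pm$, and
\begin{equation}\label{lam}
\sum_Q\int_{\varpi^{-1}(Q)}(T_\pm-T_{\pm,Q})\wedge\varpi^*\omega_{\PP^1}=O(\ell^2).
\end{equation}
In particular $T_\pm$ have rank one almost everywhere. Their pointwise minimum $S$
is thus defined, and it is not zero.

A disc is tangent to a lamination only at isolated points, unless it lies in a leaf
\cite[Lemma 6.4]{BLS}. So $S_Q=\min(T_{+,Q},T_{-,Q})$ is an integral of common
leaves, and is closed over $Q$. Also $S-S_Q$ satisfies \eqref{lam}, and its total
mass tends to zero with $\ell$. Use finitely many shifted grids and a subordinate
partition of unity $\chi_Q$ with $|d\chi_Q|=O(1/\ell)$. For a test form $\gamma$,
the Cauchy--Schwarz inequality gives
$$\langle S,d\gamma\rangle=\sum_Q\langle S-S_Q,d(\chi_Q\gamma)\rangle\to0 .$$
So $S$ is closed. Now $S\le T_\pm$ gives $[S]\theta_\pm\le\theta_\pm^2=0$. Hence $S$
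is supported on $Z\cap W$, which $T_\pm$ do not charge. This is a contradiction.

For the second assertion we optimize in $n$. If $|\beta|>1$, then $\Xi=0$ at once.
If $|\beta|<1$, then $\Xi(v,\bar v)=0$ on both kernels, which suffices when
$\Xi\ge0$. If also $\beta\ne0$, then $\Xi(v,\bar v)$ vanishes to order greater than
one along one of the kernels. That kernel then lies in the left and right kernels of
$\Xi$, so $\Xi=0$.
\end{proof}

\begin{claim}\label{lelong}
At a very general point, all closed positive currents in $\theta$ have Lelong number
zero. If such a current has a positive Lelong number somewhere, then it has one along
an invariant curve or divisor.
\end{claim}

\begin{proof}
We use a consequence of Demailly's regularization \cite{De}. If a current in a nef
class $\alpha$ on a $d$-fold has Lelong numbers $\nu_i$ at points which are isolated
in its Lelong upper level sets, then $\alpha^d\ge\sum\nu_i^d$.

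Let $S$ be a current in $\theta$. Its divisorial components are orthogonal to $\zeta$,
so they lie in $Z$. Suppose that $S$ has Lelong number $c>0$ along a curve
$C\not\subset Z$. Restricting to general ample surfaces shows that $\theta^2-c^2C$ is
pseudo-effective. So $C$ is $\theta$-trivial, and the curves $f^n(C)$ have bounded
degree. They cannot sweep out a surface, as it would lie in $Z$, nor can they cover
$X$. So $C$ is invariant. There are no other Lelong numbers outside $Z$, since
$\theta^3=0$.

Finally, let $D$ be a component of $Z$ not charged by $S$. The regularizations of $S$
restrict to positive currents of arbitrarily small mass on $D$. So $S$ has no Lelong
numbers on $D$.
\end{proof}

Our standing assumptions, the divisor $Z$, and all statements about slopes are
unaffected when $(X,f)$ is replaced by its conjugate under an automorphism of $\C$.

\begin{claim}\label{rigid}
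After replacing $(X,f)$ by a conjugate, $T$ is the only closed positive current in
the class $\theta$.
\end{claim}

\begin{proof}
{\it Step 1: heights.}
Let $X$, $f$, $H$ and generators of $\Pic(X)$ be defined over a finitely generated
field. Let $\mathcal B$ be a normal projective model of this field over $\Z$, of
dimension $e+1$. Choose an ample effective arithmetic divisor $\bar B$ on $\mathcal B$
with positive Green function, such that $(X,f)$ spreads out to a smooth family off its
support. We work with Hermitian $\R$-line bundles on normal projective models extending
this family. All their intersection numbers are tacitly multiplied by $\bar B^e$.
A section is {\it small} if it is integral and has supremum norm at most one. For
almost every $b\in\mathcal B(\C)$ with respect to $db=c_1(\bar B)^e$, the fibre $X_b$
is a conjugate of $X$.

Let $\bar H$ be the Fubini--Study model of $H$. Choose a linear map $D\mapsto\iota(D)$
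lifting classes to Hermitian bundles. The vertical divisors $f^*\iota(D)-\iota(f^*D)$
lie between $\pm C\|D\|\bar B$. Summing a geometric series gives
\begin{equation}\label{cauchy}
\lambda^{-n}(f^{\pm n})^*\bar H=\iota\big(\lambda^{-n}(f^{\pm n})^*H\big)+V_n^\pm ,
\end{equation}
where $V_n^\pm$ is vertical, and $V^\pm_n-V^\pm_{n'}$ lies between $\pm o(1)\bar B$ as
$n,n'\to\infty$. So the nef bundles \eqref{cauchy} have limits $\bar\theta_\pm$, to
which intersection numbers extend by continuity (cf.\ \cite{YZ2}). We have
$f^*\bar\theta_\pm=\lambda^{\pm1}\bar\theta_\pm$. Put
$\bar\theta=\bar\theta_++\bar\theta_-$. We show that
\begin{equation}\label{zero}
\bar\theta^3\bar H=0 .
\end{equation}

By the arithmetic Hodge index theorem \cite{YZ}, the bilinear form given by a product
of two nef classes has at most one positive eigenvalue. Let $F$ be the trivial bundle
with a constant positive Green function. For the $f$-invariant form
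$\bar\theta_+\bar\theta_-$, the vector $F$ is isotropic and not in the kernel, while
$\bar\theta_+$ is orthogonal to $F$ and has non-negative square. So $\bar\theta_+-cF$
lies in the kernel, and $c=0$ by applying $f^*$. Thus
$\bar\theta_+^2\bar\theta_-\bar H=0$. For the form $\bar\theta_+\bar H$, the vector
$\bar\theta_+$ is now orthogonal to the positive vector $\bar\theta_-+F$. So
$\bar\theta_+^3\bar H=0$. By symmetry we get \eqref{zero}.

\medskip
{\it Step 2: derivatives.}
We shall choose $\delta$, $\kappa$, $\ep$, $1/n$, $1/m$ in this order, each small in
terms of the preceding ones. Put
$$\bar L=\lambda^{-n}\big((f^n)^*\bar H+(f^{-n})^*\bar H\big)+\ep\bar H,$$
with the coefficients perturbed negligibly so as to be rational. On each fibre its
curvature is $T+dd^cw+\ep\omega+o(\ep)$, with $w$ uniformly small.

Cover $X$ by finitely many Zariski charts with \'etale coordinates and trivializations
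of the generators of $\Pic(X)$. Let $\partial^I$ denote the divided partial derivatives
in one chart. There is an effective arithmetic divisor $\bar{\mathcal A}$, depending on
$\delta$ only and with generic fibre outside the chart, with the following property:
\begin{center}
if $s$ is a small section of $m\bar L$, then\\
$\partial^Is$ is a small section of $m(\bar L+\delta\bar B)+|I|\bar{\mathcal A}$.
\end{center}
Indeed, by \eqref{cauchy}, up to a vertical error between $\pm\delta\bar B/4$, the
bundle $\bar L$ is a combination with bounded coefficients of finitely many fixed
Hermitian bundles on a fixed model. Apply Cauchy's inequality on coordinate polydiscs
on which the weights of this combination vary by at most $\delta/4$ times the minimum
of the Green function of $\bar B$. At all but finitely many prime divisors of the model
the radius can be taken to be one. At the others there is a positive radius on which
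the weights are constant. At complex points, \L ojasiewicz's inequality allows a radius
equal to a small constant times a power of the distance to the boundary of the chart in
the model. These radii define $\bar{\mathcal A}$. We take the complex polydiscs to
shrink as $\delta\to0$.

Choose an ample $\bar A$ such that $\bar A-\bar{\mathcal A}$ is generated by small
sections, for each chart. Put $\bar N=\bar L+2\delta\bar B+\kappa\bar A$. This is nef.
By \eqref{zero}, both $\bar N^2\bar\theta\bar H$ and $\bar N^3\bar H$ are $O(\delta)$.

\medskip
{\it Step 3: Wronskians.}
For large divisible $m$, monomials give a basis $s_1,\dots,s_d$ of $H^0(X,mL)$
consisting of small sections. Consider the determinants $\det(\partial^{I_j}s_i)$ with
$\sum|I_j|\le\kappa md$, in all the charts. Multiplied by small generators, they give
small sections $\sigma$ of $md\bar N$; the factor $d!$ is absorbed by $\delta\bar B$.
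Put
$$\psi=\frac1{md}\log\max_\sigma\|\sigma\|\le0 .$$

If all sections of $mL$ vanish to order at most $\kappa m$ at $x$, then $x$ is not a
base point of this system. By Claim \ref{lelong} and the semicontinuity of Lelong
numbers, at a fixed very general point these orders are at most $\kappa'm$, where
$\kappa'\to0$ as $L\to\theta$. So some determinant is non-zero and has class close to
$md\,\theta$. Its multiplicity along any prime divisor $D\not\subset Z$ is less than
$\kappa md/2$. For otherwise such divisors $D$ would have bounded degree and
$D\zeta\to0$, so that $D\zeta=0$. Derivatives of a determinant are combinations of
determinants. Hence the fixed divisors of our system lie in $Z$.

Blow up the base ideal and write $\bar N=\bar P+\bar E$. Here $\bar P$ is nef, and
$\bar E$ is effective with Green function given by $-\psi$. We have
$\bar N^2\bar\theta\bar H\ge\bar E\bar P\bar\theta\bar H$ and
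$\bar N^3\bar H\ge\bar E\bar P^2\bar H$. Put $\omega_\psi=c_1(\bar N)+dd^c\psi$ on $X_b$.
Since $T\wedge[Z]=0$, we obtain
\begin{equation}\label{small}
\int db\int_{X_b}(-\psi)\,\omega_\psi\wedge S\wedge\omega=O(\delta)
\end{equation}
for $S=T$. If the system has no base points on $X$, this also holds for $S=\omega_\psi$.
By Fatou's lemma we can fix a conjugate $X_b$, now called $X$, and a sequence of
parameters with $\delta\to0$, for which the lower limit in $m$ of the inner integral
tends to zero.

\medskip
{\it Step 4: comparison with an arbitrary potential.}
Let $\phi$ be a bounded quasi-psh function with $T_\phi=T+dd^c\phi\ge0$, and put
$$\mathrm E(\phi)=\frac1{3\theta^2H}\int\phi\,(T^2+T\wedge T_\phi+T_\phi^2)\wedge\omega .$$
This is the limit of the normalized Monge--Amp\`ere energies of $\phi-w$ in the classes
$L$. Approximate $\phi-w$ from above by a smooth $c_1(\bar L)$-psh function $\phi'$.
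The Gram determinant of the $s_i$ for a probability volume form is at most one. By the
Berman--Boucksom formula for ratios of volumes of unit balls \cite{BB}, the Gram
determinant for the weight $e^{-2m\phi'}$ is at most
$\exp(-2md(\mathrm E(\phi)-o(1)))$. Now express our determinants in a basis orthonormal
for this weight, and apply Cauchy's inequality as in Step 2. For each $x$ and $\eta>0$
we get, eventually,
$$\psi\le\phi(x)-\mathrm E(\phi)+\eta\quad\text{on a fixed ball $O$ about $x$.}$$

Suppose that $\phi(x)<\mathrm E(\phi)$. Then $\psi\le-3c<0$ on such a ball. By Fatou's
lemma, for almost every $W\in|H|$ the integral $\int_W(-\psi)\,\omega_\psi\wedge S$ tends
to zero along a subsequence. As $\theta|_W$ is big, there is a function $\varrho\le0$ on
$W$, continuous apart from logarithmic poles, with $T+dd^c\varrho\ge c'\omega$. For small
$s>0$ put $v=s\varrho-w-2c$, so that $\omega_v\ge sc'\omega$. The comparison principle
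gives
$$\int_{\{\psi<v\}}\omega_v\wedge T\le\int_{\{\psi\le v\}}\omega_\psi\wedge T
\le\frac1c\int_W(-\psi)\,\omega_\psi\wedge T\longrightarrow0 .$$
The set $\{\psi<v\}$ eventually contains $O\cap\{s\varrho>-c/2\}$. Letting $s\to0$ and
varying $W$ shows that $T=0$ on $O$. If \eqref{small} is available with $S=\omega_\psi$,
the same argument with $\omega_v^2$ and $\omega_\psi^2$ gives an outright contradiction.

Thus $\phi(x)\ge\mathrm E(\phi)$ for $x\in\Supp T$, and for every $x$ if there are no base
points. At such a point, every $T$-psh function $\phi$ attains its supremum. Indeed, if
$\phi(x)<a<\sup\phi$, then $\mathrm E(\max(\phi,a))\le a$. So $\phi\le a$ almost everywhere
for $T^2\wedge\omega$. The domination principle \cite{BEGZ} on the surfaces $W$ then gives
$\phi\le a$, which is false.

\medskip
{\it Step 5: there are no base points.}
Suppose that a $T$-psh function $\phi$ with $\sup\phi=0$ has a positive Lelong number. By
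Claim \ref{lelong} it has one along an invariant subvariety $Y$. By Step 4, $\phi=0$ on
$\Supp T$, so $Y$ is disjoint from $\Supp T$. The functions $\phi\circ f^j$, $j\in\Z$, are
non-positive and psh off $\Supp T$, with the same Lelong number along $Y$. So their
regularized upper envelope $u$ is invariant, and equals $-\infty$ on $Y$. As
$\phi\le u\le0$ with equality on $\Supp T$, the function $u$ is $T$-psh.

We have $dd^cu\ge0$ off $\Supp T$. On $\Supp T$, where $u$ is maximal, Kato's inequality
gives $R:=-\mathbf 1_{\Supp T}\,dd^cu\ge0$. The current $R$ is invariant and $R\le T$. So
$R=0$ by Claim \ref{trans}, and $u$ is psh on $X$. This is absurd.

So no current in $\theta$ has a positive Lelong number. Hence, for $L$ close to $\theta$,
sections of $mL$ vanish to order at most $\kappa m$ at every point. This algebraic statement
holds on all conjugates. We repeat Steps 3 and 4, now without base points. On a suitable
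conjugate, every $T$-psh function attains its supremum everywhere, and so is constant.
\end{proof}

\begin{setup}\label{conseq}
We fix such a conjugate. By \ref{U}(d), a quasi-psh function on $U$ with
$dd^c\phi\ge-CT$ and at most logarithmic growth along $Z$ is constant.

Let $M$ be invariant with $M\zeta=0$. Claim \ref{exist}(2) gives positive currents in
$\pm M+J+C\theta$, and their sum must be $2[J]+2CT$. Hence $M=M'+J'$, where $J'$ is
supported on $Z$ and both classes $C\theta\pm M'$ are nef.
\end{setup}

\begin{claim}\label{oneexp}
Let $E$ be a minimal semistable equivariant bundle. For every ergodic probability measure
carried by $U$, the Lyapunov exponents of $f$ on $E$ all coincide.
\end{claim}

\begin{proof}
{\it Step 1: an algebra of endomorphisms.}
Take $h$ as in Claim \ref{exist}(1). By \ref{conseq}, $\det h/\det h_0$ is constant. So $h$
and $h^{-1}$ are locally bounded on $U$. Their entries lie in the algebra $\mathcal D$ of
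functions that are locally linear combinations of bounded psh functions. Elements of
$\mathcal D$ have gradients in $L^2$, their $\partial\db$ are measures, and the Leibniz rules
hold up to this order. The Chern connection $\nabla=\partial_h+\db$ and its curvature are
therefore defined (cf.\ \cite{Ra}). The trace-free curvature $F_h$ is bounded above by $CT$,
and hence $|F_h|\le C'T$.

Let $\fA$ consist of the $h$-bounded endomorphisms $u$ of $E|_U$, with entries in
$\mathcal D$, such that $|\nabla u|^2\le CT$ and $|\db\partial_hu|\le CT$ for some $C$.
This is an algebra, and it is stable under adjoints. Traces of its elements are constant by
\ref{conseq}. Applied to $u^*u$, this shows that evaluation at a point is injective. So $\fA$
is finite-dimensional and semisimple.

Let $h'=h(u\,\cdot,\cdot)$ be another non-degenerate admissible form. All the functions
$\det(h+sh')/\det h_0$ are constant, so $u$ has constant eigenvalues. We have
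$$\db\partial_hu=u(F_{h'}-F_h)+\db u\wedge u^{-1}\partial_hu .$$
Taking the trace gives $|\nabla u|^2\le CT$, and then $u\in\fA$. So $\fA$ does not depend
on $h$.

Rescale the action of $f$ on $E$ by a positive function so that it preserves $\det h_0$.
This does not change differences of exponents. Now $f$ preserves admissibility, and acts on
$\fA$. After iteration the action is inner, say $f^*u=a^{-1}ua$. Then $f=ca$, where $c$
commutes with $\fA$. The endomorphism $c^*c$ is central in $\fA$, so after modifying $a$ we may
assume that $c$ is unitary. Thus $f^n=c^na^n$.

Let $p_i\in\fA$ be the spectral projections of $a$, grouped by the modulus of the eigenvalues.
They are invariant. Changing $h$, we may assume that they are orthogonal. If there is only one,
the claim follows from Poincar\'e recurrence. So suppose that there are several. If all were
holomorphic, then by \ref{U}(b) they would split $E|_U$ into invariant algebraic summands of
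slope $\mu(E)$, contrary to minimality. Hence $\Phi=p_j(\partial_hp_j)p_i\ne0$ for some $i\ne j$.

\medskip
{\it Step 2: a foliation.}
The finite-dimensional space spanned by $p_j\fA p_j\cdot\Phi\cdot p_i\fA p_i$ is stable under
$f^*$ and under conjugation by $a$, and these operators commute. Let $\Psi$ be a common
eigenvector. The Hermitian form $\sigma(v)=|\Psi(v)|_h^2$ on $T_U$ satisfies $\sigma\le CT$ and
$f^*\sigma=\Lambda\sigma$ for some $\Lambda>0$. By Claim \ref{trans}, $\Lambda=\lambda^{\pm1}$.
By symmetry assume that $\Lambda=\lambda$. Then $\sigma$ vanishes on $\ker T_+$, and so
$\sigma\le CT_+$.

The current $\Xi=p_j(\db\Psi)p_i$ has the same eigenvalue for $f^*$ as $\Psi$, and
$|\Xi|\le CT$. So $f^n$ multiplies its norm by $\lambda^{n/2+o(n)}$. By Claim \ref{trans},
$\Xi=0$. Thus $\Psi$ is holomorphic for the metric connection induced on
$\operatorname{Hom}(p_iE,p_jE)$, whose $(1,1)$-curvature is bounded by $CT$. It follows that
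\begin{equation}\label{logpsh}
dd^c\log|\Psi(v)|_h\ge-CT
\end{equation}
for local holomorphic vector fields $v$.

To justify \eqref{logpsh} at this regularity, restrict to almost every line in a given direction.
There $\db\Psi(v)=b\,\Psi(v)$, where $b$ is linear in $\db p_i$ and $\db p_j$. As $T$ has H\"older
potentials, the integral of $|b|^2$ over discs of radius $\ell$ is $O(\ell^\eta)$ for some
$\eta>0$. So the Cauchy transform gives a continuous invertible local solution of $\db G=bG$, with
entries in $\mathcal D$. In the frame $G$ the section $\Psi(v)$ is holomorphic, and \eqref{logpsh}
is the usual curvature inequality.

By \eqref{logpsh}, the mollifications of $\sigma$ converge pointwise to a form which has its
generic rank off a pluripolar set. Mollifying $\sigma\le CT_+$ and using $T_+\wedge T_+=0$ gives
$\sigma\wedge T_+=0$. So $\sigma$ has rank one. By Definition \ref{adm} and \ref{U}(b), its kernel
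is defined by an invariant saturated line subsheaf $\cN\subset\Omega_X$. For a local generator
$\alpha$ of $\cN$, write $\sigma=e^{2\varphi}i\alpha\wedge\bar\alpha$. The curvature $dd^c\varphi$
is invariant, so
\begin{equation}\label{curv}
dd^c\varphi\ge-C(\lambda^nT_++\lambda^{-n}T_-)\qquad(n\in\Z).
\end{equation}
We have $\alpha\wedge T_+=0$, and hence $d\alpha\wedge T_+=0$. Since $T_+\ge\sigma/C$ has full
support, $\alpha\wedge d\alpha=0$.

\medskip
{\it Step 3: a closed form.}
Let $\Sigma$ be the union of $Z$ and the singular set of this foliation. Off $\Sigma$, take
$\alpha=dz$ locally. By \eqref{curv}, $\varphi$ is psh along the leaves, so $dd^c\sigma\ge0$. Let
$\chi_R=\chi(\varrho/R)$ be a cutoff, with $\varrho$ quasi-psh and with poles along $\Sigma$. Then
$\pm dd^c\chi_R$ is dominated by a closed positive form of mass $O(1/R)$. As $\sigma\le CT_+$, we
get $\int\chi_R\,dd^c\sigma\wedge\omega=O(1/R)$. So $dd^c\sigma=0$, which forces $\varphi$ to
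depend on $z$ only. The negative part of $dd^c\varphi$ now vanishes, by \eqref{curv} and Claim
\ref{trans}.

Thus $\varphi$ is psh on $U$. It has at most logarithmic growth along $Z$, as $\sigma$ is
integrable. So $dd^c\varphi$ extends to a positive current $S$ in a class $\cN+J$, with $J$ on $Z$.
The product $S\wedge T_+$ is supported on $\Sigma$, where $\theta$ is numerically trivial. Hence
$\cN\cdot\zeta=0$. By \eqref{hodge} and \ref{U}(c), $\varphi$ is pluriharmonic on $U$.

So locally on $U$ we have $\sigma=i\,dg\wedge d\bar g$, with $g$ holomorphic and unique up to an
isometry of $\C$. The monodromy of $g$ is finite by Claim \ref{basic}(2). Then $g$ is a
non-constant holomorphic function on a finite cover of $U$, contradicting \ref{U}(b).
\end{proof}

\begin{setup}\label{slopezero}
{\bf Proof of Theorem \ref{ThA} when $\mu_{\max}(T_X)=0$.}
Take an ergodic measure of maximal entropy $\log\lambda$. It is carried by $U$: since $\theta_\pm$
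vanish on $Z$, the entropy on $Z$ is smaller. By Ruelle's inequality it has Lyapunov exponents of
both signs.

Let $E\subseteq T_X$ be a saturated invariant subsheaf of slope zero and least positive rank. By
Claim \ref{oneexp} it has a single exponent $\chi$, so $E\ne T_X$. By Claim \ref{nofol}, $E$ has
rank two and is not integrable. The bracket $\det E\to T_X/E$ is then non-zero. Its zero divisor
lies in $Z$, because $T_X/E$ has non-positive slope. So the exponents on $T_X$ are
$\chi,\chi,2\chi$. These do not have both signs, a contradiction.

\medskip
By Claim \ref{basic}(3), it remains to treat the case $\mu_{\min}(\Omega_X)>0$, which we now assume.
\end{setup}

\begin{claim}\label{three}
There is a finite invariant measure $\nu\ne0$, charging no proper subvariety, whose Lyapunov
exponents are almost everywhere of the form $\chi_+>0>\chi_-$, with middle exponent zero.
\end{claim}

\begin{proof}
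We first construct symmetric differentials. Fix a small $\delta>0$ and then a large $t$. Take
$A$ close to $\theta$ and $Y\in|NA|$ as in Claim \ref{exist}, and let $C\subset Y$ be a general
curve in a large multiple of $A$. The bundle $\cV=S^m\Omega_X(-m\delta H)$, of rank $\rho$, has
minimal slope at least $cm$ for $A^2$, with $c>0$ fixed. So $H^2(Y,\cV(kY))=0$ for $k\ge0$, and
$h^2(X,\cV(kY))$ does not increase with $k$. Riemann--Roch gives
$$h^0(X,\cV(mtA))\ge\tfrac12m^2t^2\,c_1(\cV)A^2-O(t)\,m^3\rho .$$
Suppose that these sections generate a subsheaf of corank $k$. Filter them by orders of vanishing
along $Y$ and $C$. Only twists $\cV(msA)$ with $s\ge-O(1)$ contribute, as one sees from slopes for
$AH$. Bounding sections on $C$ by degrees, we get
$$h^0(X,\cV(mtA))\le\tfrac12m^2t^2\big(c_1(\cV)A^2-cmk\big)+O(t)\,m^3\rho .$$
So $k/\rho=O(1/t)$. The base multiplicities over a general point of $X$ are therefore small. They
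can be removed by adding a small ample class on the projectivized tangent bundle \cite{De}.

We obtain a continuous Finsler pseudo-norm on $T_X$ such that
$\tau\omega\le\|\cdot\|^2\le C\omega$, where $\tau\ge0$ is continuous and positive on a Zariski open
set, and such that $dd^c\log\|v\|\ge c'\omega-CT$. Put $g_l=\max_{|n|\le l}(f^n)^*\|\cdot\|^2$. On a
smooth curve $\Gamma$, the Gauss--Bonnet formula gives
$$c''\int_\Gamma g_l\le2g(\Gamma)+C_l\,\theta\cdot\Gamma,$$
with $c''>0$ independent of $l$. Take $\Gamma=f^k(H_1)\cap f^{-k}(H_2)$ for general $H_i\in|H|$.
Then $g(\Gamma)=O(\lambda^{2k})$ and $\theta\cdot\Gamma=O(\lambda^k)$. Average over the $H_i$, divide
by $\lambda^{2k}$, and let $k\to\infty$. Testing with partitions of unity shows that
$$\nu=\sup_{n\in\Z}\ (f^n)^*(\tau\omega)\wedge T_+\wedge T_-$$
has finite mass. This measure is invariant, and is equivalent to $\nu_0=\omega\wedge T_+\wedge T_-$,
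which charges no subvariety. The density of $T_+\wedge T_-$ with respect to $\nu$ is a non-zero
invariant semi-definite tensor. By recurrence, the vectors in its range have exponent zero.

Suppose that the top exponent is zero on a set of positive measure. By Pesin theory, for almost every
$x$ in this set and each $\eta>0$, the map $f^n$ sends a ball $B(x,c_xe^{-\eta n})$ into one of
finitely many fixed coordinate balls. There $T_+=\lambda^{-n}(f^n)^*T_+$ has a potential of size
$O(\lambda^{-n})$. By the Chern--Levine--Nirenberg inequality, the concentric ball of half the radius
has $\nu_0$-mass $O(\lambda^{-n})$. For small $\eta$ this is less than the seventh power of its radius,
which can happen only on a null set. So the top exponent is positive. The same argument applies to
$f^{-1}$.
\end{proof}

\begin{setup}\label{end}
{\bf End of the proof of Theorem \ref{ThA}.}
Refine the Harder--Narasimhan filtration of $T_X$ to an invariant filtration with minimal semistable
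factors. By Claims \ref{oneexp} and \ref{three}, all the factors have rank one. Assume that the
invariant divisors have simple normal crossings. We thus have an invariant saturated line bundle
$L\subset\Omega_X(\log Z)$ and an invariant foliation $\cG$ of rank one, with $L\zeta>0$ and
$K_\cG\cdot\zeta>0$.

\medskip
{\it Step 1: $L$ is pseudo-effective modulo $Z$.}
Let $P$ be the sum of $K_\cG$ and of the invariant prime divisors outside $Z$ which are generically
transverse to $\cG$. It is invariant and pseudo-effective, and $P\zeta>0$.

Let $D\not\subset Z$ be an invariant prime divisor. Then $P|_D$ is pseudo-effective. Indeed, if $D$ is
transverse to $\cG$, then $(K_\cG+D)|_D$ is effective. If $D$ is tangent to $\cG$ and $K_\cG|_D$ is not
pseudo-effective, the leaves in $D$ are algebraic. They then form a covering family of $\theta$-trivial
curves on $D$, whereas $\theta|_D$ is big.

By \ref{conseq} we can write $L=aP+M+J$, with $a>0$, with $J$ supported on $Z$, and with $C\theta\pm M$
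nef. The class $M$ vanishes on $Z$ and on all $\theta$-trivial pseudo-effective curve classes. The
divisorial Zariski decomposition of $P$ is invariant. With the preceding paragraph, it shows that $P^2$
is such a class modulo curves in $Z$. So $P^2M=0$.

By the Hodge index theorem, $L\theta B>0$ for ample $B$. By the Bogomolov--Sommese theorem, $L$ is not
big on a general ample surface. So $-L^2$ is pseudo-effective, and $L^2M=0$. Applying \eqref{ray} to
$(C\theta+M)^2$ gives $M^2=c\zeta$. Therefore
$$0=L^2M=2ac\,P\zeta .$$
So $M^2=0=M\theta$, and $M=0$ by the Hodge index theorem on $W$.

\medskip
{\it Step 2: $L$ is pseudo-effective.}
By Step 1 we can write $L\equiv P'-N$. Here $N=\sum n_iE_i$ is supported on $Z$, with all $n_i>0$, and
$P'$ and all the $P'|_{E_i}$ are pseudo-effective. Suppose that $N\ne0$.

The bundle $L|_{E_i}$ maps non-trivially either to $\OO_{E_i}$, by the residue, or to the logarithmic
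cotangent bundle of $E_i$. So it is not big, and there is a non-zero nef class $\gamma_i$ on $E_i$ with
$L\gamma_i\le0$. Then $N\gamma_i\ge0$. The matrix $(E_j\gamma_i)$ has non-negative off-diagonal entries.
So the Perron--Frobenius theorem gives a non-zero combination $\gamma=\sum c_i\gamma_i$, with $c_i\ge0$,
such that $E_j\gamma\ge0$ for all $j$. The class $\gamma$ is non-negative on every prime divisor, hence
movable \cite{BDPP}, and it is $\theta$-trivial. By \eqref{ray} it is a positive multiple of $\zeta$.
This contradicts $L\gamma\le0$.

\medskip
{\it Step 3: conclusion.}
If $L$ defines a foliation, then $K_X+Z-L$ is pseudo-effective by Claim \ref{basic}(3). If it does not,
then $\alpha\wedge d\alpha$ is a non-zero section of $K_X+Z-2L$, where $\alpha$ is the inclusion of $L$.
In both cases $L$ and $K_X+Z-L$ are pseudo-effective. By log abundance for threefolds \cite{KMM}, the
pair $(X,Z)$ has a good minimal model. Its Kodaira dimension is zero, since $f$ is primitive and of
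infinite order.

So $K_X+Z$, and hence $L$, has numerical dimension zero. As $q(X)=0$, a multiple of $L$ is linearly
equivalent to an effective invariant divisor. Extracting a root of its equation gives a non-zero
logarithmic $1$-form on a finite \'etale cover of an invariant Zariski open set. This cover has $b_1>0$,
contradicting Claim \ref{basic}(2). Theorem \ref{ThA} is proved.
\end{setup}

\begin{setup}
{\bf Proof of Corollary \ref{CorB}.}
Take an equivariant resolution. By \cite{DS} there are three nef eigenclasses of $G$ with non-zero
product, and the logarithms of their characters embed $G$ as a lattice in the plane $x_1+x_2+x_3=0$.
We have $\log d_1=\max x_i$ and $\log d_2=-\min x_i$. So some $g\in G$ has $d_1(g)\ne d_2(g)$. It is
primitive by the product formula \cite{DN}.

By the proof of Theorem \ref{ThA}, either $X$ is birational to an abelian variety, or $g$ has finitely
many invariant prime divisors and a characteristic finite cover of their complement is birational to
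one. The group $G$ preserves this complement, so its elements lift to the cover. Birational self-maps of
an abelian variety are regular.
\end{setup}

\begin{setup}
{\bf Proof of Corollary \ref{CorC}.}
If $f$ is primitive, Theorem \ref{ThA} gives $d_1(f)=|\alpha|^2$ for an eigenvalue $\alpha$ of its lift
on $H^1(A,\Z)\cong\Z^{\oplus6}$. Otherwise an iterate $f^k$ preserves a fibration whose base or general
fibre is a surface. By \cite{DN}, $d_1(f^k)=d_2(f^k)$ is then the spectral radius of an isometry of a
hyperbolic sublattice of the N\'eron--Severi group of that surface. So it is a Salem number or a quadratic
unit. The same holds for $d_1(f)$, since $d_1(f)^{\pm1}$ are the only eigenvalues of their moduli on
$H^{1,1}(X)$ by \cite{Tr}.
\end{setup}

\begin{thebibliography}{BDPP}

\bibitem[BLS]{BLS} E.~Bedford, M.~Lyubich and J.~Smillie, Polynomial diffeomorphisms of $\C^2$. IV,
Invent. Math. 112 (1993).

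\bibitem[BB]{BB} R.~Berman and S.~Boucksom, Growth of balls of holomorphic sections and energy at
equilibrium, Invent. Math. 181 (2010).

\bibitem[BP]{BP} B.~Berndtsson and M.~P\u aun, Bergman kernels and the pseudoeffectivity of relative
canonical bundles, Duke Math. J. 145 (2008).

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, The pseudo-effective cone
of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).

\bibitem[BEGZ]{BEGZ} S.~Boucksom, P.~Eyssidieux, V.~Guedj and A.~Zeriahi, Monge--Amp\`ere equations in big
cohomology classes, Acta Math. 205 (2010).

\bibitem[BD]{BD} J.-Y.~Briend and J.~Duval, Exposants de Liapounoff et distribution des points
p\'eriodiques d'un endomorphisme de $\C\PP^k$, Acta Math. 182 (1999).

\bibitem[CDY]{CDY} B.~Cadorel, Y.~Deng and K.~Yamanoi, Hyperbolicity and fundamental groups of complex
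quasi-projective varieties, arXiv:2212.12225.

\bibitem[Ca]{Ca} F.~Campana, Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des
vari\'et\'es k\"ahl\'eriennes compactes, J. Inst. Math. Jussieu 10 (2011).

\bibitem[CP]{CP} F.~Campana and M.~P\u aun, Foliations with positive slopes and birational stability of
orbifold cotangent bundles, Publ. Math. IH\'ES 129 (2019).

\bibitem[CD]{CD} S.~Cantat and C.~Dupont, Automorphisms of surfaces: Kummer rigidity and measure of maximal
entropy, J. Eur. Math. Soc. 22 (2020).

\bibitem[De]{De} J.-P.~Demailly, Regularization of closed positive currents and intersection theory,
J. Algebraic Geom. 1 (1992).

\bibitem[DN]{DN} T.-C.~Dinh and V.-A.~Nguy\^en, Comparison of dynamical degrees for semi-conjugate
meromorphic maps, Comment. Math. Helv. 86 (2011).

\bibitem[DS]{DS} T.-C.~Dinh and N.~Sibony, Groupes commutatifs d'automorphismes d'une vari\'et\'e
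k\"ahl\'erienne compacte, Duke Math. J. 123 (2004).

\bibitem[DS2]{DS2} T.-C.~Dinh and N.~Sibony, Green currents for holomorphic automorphisms of compact
K\"ahler manifolds, J. Amer. Math. Soc. 18 (2005).

\bibitem[DO]{DO} S.~Druel and W.~Ou, Codimension one foliations with numerically trivial canonical class on
singular spaces II, Int. Math. Res. Not. (2022).

\bibitem[Du]{Du} R.~Dujardin, Laminar currents in $\PP^2$, Math. Ann. 325 (2003).

\bibitem[Du2]{Du2} R.~Dujardin, Structure properties of laminar currents on $\PP^2$, J. Geom. Anal. 15 (2005).

\bibitem[GKP]{GKP} D.~Greb, S.~Kebekus and T.~Peternell, Movable curves and semistable sheaves,
Int. Math. Res. Not. (2016).

\bibitem[HPS]{HPS} C.~Hacon, M.~Popa and C.~Schnell, Algebraic fiber spaces over abelian varieties: around a
recent theorem by Cao and P\u aun, Contemp. Math. 712 (2018).

\bibitem[Ka]{Ka} Y.~Kawamata, Characterization of abelian varieties, Compositio Math. 43 (1981).

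\bibitem[KMM]{KMM} S.~Keel, K.~Matsuki and J.~McKernan, Log abundance theorem for threefolds,
Duke Math. J. 75 (1994); corrections, ibid. 122 (2004).

\bibitem[Ku]{Ku} A.~K\"uronya, Asymptotic cohomological functions on projective varieties,
Amer. J. Math. 128 (2006).

\bibitem[La]{La} A.~Langer, Semistable sheaves in positive characteristic, Ann. of Math. 159 (2004).

\bibitem[Le]{Le} J.~Lesieutre, Some constraints on positive entropy automorphisms of smooth threefolds,
Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[LB]{LB} F.~Lo Bianco, On the cohomological action of automorphisms of compact K\"ahler threefolds,
Bull. Soc. Math. France 147 (2019).

\bibitem[MM]{MM} Y.~Miyaoka and S.~Mori, A numerical criterion for uniruledness, Ann. of Math. 124 (1986).

\bibitem[Og]{Og} K.~Oguiso, Some aspects of explicit birational geometry inspired by complex dynamics,
Proc. ICM Seoul 2014, Vol. II.

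\bibitem[OT]{OT} K.~Oguiso and T.~T.~Truong, Explicit examples of rational and Calabi--Yau threefolds with
primitive automorphisms of positive entropy, J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem[Ra]{Ra} H.~Raufi, Singular hermitian metrics on holomorphic vector bundles, Ark. Mat. 53 (2015).

\bibitem[Tr]{Tr} T.~T.~Truong, The simplicity of the first spectral radius of a meromorphic map,
Michigan Math. J. 63 (2014).

\bibitem[YZ]{YZ} X.~Yuan and S.-W.~Zhang, The arithmetic Hodge index theorem for adelic line bundles,
Math. Ann. 367 (2017).

\bibitem[YZ2]{YZ2} X.~Yuan and S.-W.~Zhang, Adelic line bundles on quasi-projective varieties,
arXiv:2105.13587.

\bibitem[Z0]{Z0} D.-Q.~Zhang, Dynamics of automorphisms on projective complex manifolds,
J. Differential Geom. 82 (2009).

\bibitem[Z1]{Z1} D.-Q.~Zhang, Automorphism groups of positive entropy on minimal projective varieties,
Adv. Math. 225 (2010).

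\bibitem[Z2]{Z2} D.-Q.~Zhang, $n$-dimensional projective varieties with the action of an abelian group of
rank $n-1$, Trans. Amer. Math. Soc. 368 (2016).

\end{thebibliography}

\end{document}
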